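\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{Thm}{Theorem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\fz{\mathfrak z}
\def\fn{\mathfrak n}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{\bf On the Hodge numbers of the Milnor fibre and the Eulerian
numbers\footnote{{\it Key-words:} Hypersurface singularities, spectrum,
Milnor number, Durfee inequality, Hodge ideals, Cartier isomorphism.
\newline {\it Mathematics Subject Classification.} Primary: 32S25, 32S35,
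14B05. Secondary: 14F10, 13A35.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
K. Saito asked how far the spectrum of an isolated hypersurface
singularity of dimension $n$ is dominated by the distribution of a sum of
$n+1$ uniform variables. At the level $1$ this is the Durfee inequality
between the geometric genus and the Milnor number. We prove an inequality
that holds at every level, for every such singularity with $n\geq2$. It
is Saito's inequality summed over the levels $c,c-1,c-2,\ldots$, with the
Milnor number $\mu$ replaced by $\mu+\mu'$, where $\mu'$ is the Milnor
number of a general hyperplane section. It follows that every non-negative
convex weighting of the Hodge numbers of the Milnor fibre is bounded in
terms of the Eulerian numbers, with the optimal constant. Saito's question
in its original form is not settled here.
\end{abstract}

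\section*{Introduction}

If $f:(\C^{n+1},0)\rightarrow(\C,0)$ has an isolated critical point with
Milnor number $\mu$, its spectrum is a collection of $\mu$ rational
numbers $\alpha_1,\ldots,\alpha_\mu$ in the interval $(0,n+1)$, symmetric
about the midpoint. It records the monodromy and the Hodge filtration on
the cohomology of the Milnor fibre (see \cite{St}). We set
\[
\nu_f(c):=\#\{i\mid\alpha_i\leq c\},\qquad
h_q:=\nu_f(q+1)-\nu_f(q),\quad q=0,\ldots,n.
\]
The $h_q$ are the Hodge numbers of the Milnor fibre, and $h_0$ is the
geometric genus $p_g$ (by \cite{Sa-exp}).

The distribution of the spectrum was first studied by K. Saito in
\cite{KS}. Write
\[
\Phi_m(c):={\rm vol}\,\{t\in[0,1]^m\mid t_1+\ldots+t_m\leq c\}.
\]
For homogeneous singularities of growing degree, $\nu_f/\mu$ tends to
$\Phi_{n+1}$. Saito asked for which levels $c$ this limit dominates, that
is,
\begin{equation}\label{saito}
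\nu_f(c)<\mu\,\Phi_{n+1}(c).
\end{equation}
For $c=1$ this reads $(n+1)!\,p_g<\mu$, which for surfaces goes back to
A. Durfee \cite{Du}. Later work on the question includes
\cite{AS,Ke}, and the higher Hodge numbers appear in the study of
analytic torsion by Eriksson and Freixas i Montplet \cite{EF}.

The level $c=1$ is now well understood. It was treated for weighted
homogeneous germs by Yau and Zhang \cite{YZ}. For arbitrary germs with
$n\geq3$ a sharp form of it has been obtained recently by Liu, Yau and
Zhang \cite{LYZ}, by means of differential operators in positive
characteristic. Their Section 1.2 describes the closely related work of
Du, and that of J. Liu and of Tang for $n=2$.

These results concern the lowest piece of the Hodge filtration. Here we
look at all the pieces at once. Let $\mu'$ be the Milnor number of a
general hyperplane section of $f$. We prove (Theorem \ref{main}):

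\begin{Thm}\label{A}
Let $f$ be an isolated hypersurface singularity of dimension $n\geq2$.
Then for every real number $c$ one has:
\[
\sum_{j\geq0}\nu_f(c-j)\;\leq\;(\mu+\mu')\sum_{j\geq0}\Phi_{n+1}(c-j).
\]
\end{Thm}

By a theorem of Teissier \cite{Te} one has $\mu'\leq\mu/(d-1)$, where $d$
is the multiplicity of $f$. So the extra term $\mu'$ is of lower order
when $d$ is large.

Let $E(n+1,q)$ be the Eulerian number that counts the permutations of
$n+1$ letters with $q$ descents. At the integral levels we get
(Corollary \ref{convex}):

\begin{Thm}\label{B}
For every convex function $\varphi:\{0,\ldots,n\}\rightarrow[0,\infty)$
one has:
\[
\sum_{q=0}^n\varphi(q)\,h_q\;\leq\;
\frac{\mu+\mu'}{(n+1)!}\sum_{q=0}^n\varphi(q)\,E(n+1,q).
\]
For each $\varphi$ the coefficient of $\mu+\mu'$ is the smallest possible.
\end{Thm}

Theorem \ref{A} falls short of (\ref{saito}) in two ways. It has
$\mu+\mu'$ in place of $\mu$, and for $c>1$ it bounds a sum over several
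levels and not a single one. In exchange it has no restriction on the
level or on the singularity, and it is asymptotically sharp for every
$c$. We do not know of an earlier statement with these properties.

The proof estimates the length of one module in characteristic $p$ in two
ways. Filtering by the order of the poles gives the right-hand side of
Theorem \ref{A}. Filtering by the $p$-curvature gives the left-hand side,
because the graded pieces are then Frobenius pull-backs of those of the
Hodge filtration. For the lowest piece this is the link between
differential operators and Frobenius powers found in \cite{ABL}, and its
use to bound $p_g$ is due to the works cited above. For the higher pieces
we use the Hodge ideals of Musta\c t\u a and Popa \cite{MP1,MP2}, together
with the comparison of $p$-curvature and Higgs fields that goes back to
Katz \cite{Ka} and to Ogus and Vologodsky \cite{OV}. The main point is to
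divide by the $p$-curvature in only $n$ of the $n+1$ directions, since
then both estimates become explicit.

\section{The spectrum and the Hodge filtration}

We assume $n\geq2$ throughout. By finite determinacy we may take $f$ to be
a polynomial in coordinates $x_0,\ldots,x_n$, with $x_0=0$ a general
hyperplane. Let $A$ be the local ring of $\C^{n+1}$ at $0$, let $U$ be its
punctured spectrum, and let $X$ be the divisor of $f$. We write
$\partial_i=\partial/\partial x_i$ and $f_i=\partial_if$, and we set
\[
R:=A/(f),\qquad J:=(f_1,\ldots,f_n).
\]
Notice that $f_0$ is omitted. Denote length by $\ell$. By Teissier's
formula \cite{Te},
\begin{equation}\label{e}
e:=\ell(R/JR)=\mu+\mu'.
\end{equation}
In particular $f_1,\ldots,f_n$ is a regular sequence in $R$.

Fix a rational number $\beta\in(0,1)$ that is not congruent modulo $\Z$ to
any spectral number. The $\cD$-module $M:=A[1/f]f^{-\beta}$ has a Hodge
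filtration
\[
F_kM=I_k\,f^{-\beta-k},\qquad k\geq0,
\]
where the $I_k\subset A$ are the Hodge ideals of the $\Q$-divisor $\beta X$
(see \cite{MP1}). They are trivial on $U$. We set $G:=\gr^FM$. This is a
finitely generated graded module over $A[\xi_0,\ldots,\xi_n]$, where
$\xi_i$ is the symbol of $\partial_i$. We use the following known facts.

\medskip
\noindent{\bf (H1)} $I_0$ is the multiplier ideal of $f^{\beta-\epsilon}$
for small $\epsilon>0$ \cite{MP1}. It contains $f$ and all the $f_i$
\cite{ELSV}.

\medskip
\noindent{\bf (H2)} $(M,F)$ is a filtered direct summand of the filtered
$\cD$-module of a mixed Hodge module \cite{MP1}. Hence $G$ is
Cohen-Macaulay of dimension $n+1$ \cite[Lemme 5.1.13]{Sa-MHP}.

\medskip
\noindent{\bf (H3)} Let $\pi:Y\rightarrow{\rm Spec}\,A$ be a log
resolution of $X$ that is an isomorphism over $U$. Set
$D:=(\pi^*X)_{\rm red}$, $B:=\lceil\beta\,\pi^*X\rceil$ and
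\[
\Omega^q:=\Omega^q_Y(\log D)(-B).
\]
Let $\Sym^l$ be the space of forms of degree $l$ in $\xi_0,\ldots,\xi_n$.
Let $\cH_k$ be the complex with $\Omega^{n+1+i}\otimes\Sym^{k+i}$ in
degree $i\leq0$ and with differential $\sum_m(\pi^*dx_m\wedge)\otimes\xi_m$.
Then
\[
R^i\pi_*\cH_k=0\quad\text{for }i\neq0,\qquad R^0\pi_*\cH_k\cong G_k,
\]
compatibly with the action of the $\xi_m$. This is the graded form of
\cite[Theorem 8.1]{MP1}. Here and below we trivialize the canonical
module of $A$ by $dx=dx_0\wedge\ldots\wedge dx_n$.

\medskip
For the last two facts let $\cB=\bigoplus_{i\geq0}A\,\partial_t^i\delta$ be
the direct image of $A$ under the graph embedding of $f$. Put
$F_k\cB=\bigoplus_{i\leq k}A\,\partial_t^i\delta$. Let $V^\bullet$ be the
Kashiwara-Malgrange filtration, indexed so that $\partial_tt-\gamma$ is
nilpotent on $\gr_V^\gamma\cB$.

\medskip
\noindent{\bf (H4)} $F_kM$ is the image of $F_k\cB\cap V^\beta\cB$ under
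the $A$-linear map given by
\[
\partial_t^i\delta\mapsto\beta(\beta+1)\cdots(\beta+i-1)\,f^{-\beta-i}.
\]
This is \cite[Theorem A$'$]{MP2}.

\medskip
\noindent{\bf (H5)} Let $n_\alpha$ be the multiplicity of $\alpha$ in the
spectrum. For $\gamma<1$ the module $\gr_V^\gamma\cB$ is supported at $0$,
and
\[
\sum_{k\geq0}\ell(\gr^F_k\gr_V^\gamma\cB)\,z^k=
\frac{1}{(1-z)^{n+1}}\sum_{k\geq0}n_{\gamma+k}\,z^k.
\]
For $0\leq\gamma<1$ this says that the Hodge module of vanishing cycles is
the direct image of the vanishing cohomology from the origin (see
\cite{SS,Sa-MHP,Sa-mic}). The case $\gamma<0$ follows from the isomorphisms
$\partial_t:F_k\gr_V^{\gamma+1}\rightarrow F_{k+1}\gr_V^{\gamma}$.

\begin{lemma}\label{hilbert}
Set $c_k:=\ell(A/I_k)$. Then
\[
(1-z)^{n+1}\sum_{k\geq0}c_k\,z^k=\sum_{k\geq0}\nu_f(\beta+k)\,z^k.
\]
\end{lemma}

\begin{proof}
For $g\in A$ one has
\[
(\partial_tt-\beta)(g\,\partial_t^i\delta)=
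fg\,\partial_t^{i+1}\delta-(\beta+i)\,g\,\partial_t^i\delta.
\]
So the map in (H4) identifies $F_k\cB/(\partial_tt-\beta)F_{k-1}\cB$ with
$Af^{-\beta-k}$. Hence $A/I_k$ is the cokernel of
\[
\partial_tt-\beta:\;F_{k-1}(\cB/V^\beta\cB)\longrightarrow
F_k(\cB/V^\beta\cB).
\]
This map is injective, because $\partial_tt-\beta$ is invertible on
$\gr^\gamma_V\cB$ for $\gamma<\beta$. Thus $c_k$ is the length of
$\gr^F_k(\cB/V^\beta\cB)$. The lemma follows by summing (H5) over all
$\gamma<\beta$.
\end{proof}

\section{A Koszul complex for the Hodge filtration}

In this section we compute the Hilbert function of
\[
\overline G:=G/(\xi_1,\ldots,\xi_n)G.
\]
We compare $G$ with the graded module of the pole order filtration
$Af^{-\beta-k}$ of $M$. After rescaling the generators, that module is
\[
G^{\rm pol}=A\oplus Ry\oplus Ry^2\oplus\ldots,
\]
with $\xi_i$ acting as $f_iy$. The natural map $G\rightarrow G^{\rm pol}$ is
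an isomorphism over $U$. We denote by $H_b(-)$ the Koszul homology with
respect to $\xi_1,\ldots,\xi_n$. It is graded so that the Koszul complex
of $G$ in degree $k$ has terms $\bigwedge^bA^n\otimes G_{k-b}$.

\begin{lemma}\label{koszul}
The map $H_b(G)\rightarrow H_b(G^{\rm pol})$ is an isomorphism for all
$b\geq1$.
\end{lemma}

\begin{proof}
Let $\iota$ denote contraction with $(f_1,\ldots,f_n)$. This sequence is
regular in $R$. So for $1\leq b\leq n$ the module $H_b(G^{\rm pol})$ is
concentrated in degree $b$, where it equals
\[
Z_b:=\ker\Big(\iota:\textstyle\bigwedge^bA^n\rightarrow
\bigwedge^{b-1}R^n\Big)=
f\bigwedge^bA^n+\iota\bigwedge^{b+1}A^n.
\]
The quotient $\bigwedge^bA^n/Z_b$ is a $b$-th syzygy of $R/JR$ over the
Cohen-Macaulay ring $R$, so it has depth $b$. Hence
\begin{equation}\label{depth}
{\rm depth}\,Z_b\geq b+1.
\end{equation}

The module $H_b(G)$ vanishes in degrees less than $b$, and $H_b(G)_b$ is a
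submodule of $Z_b$. By (H1), the elements $f$ and $f_i$ lie in $I_0$.
Moreover,
\[
\partial_i(f\cdot f^{-\beta})=(1-\beta)f_if^{-\beta}\in F_0M,\qquad
\partial_i(f_mf^{-\beta})=\partial_m(f_if^{-\beta}).
\]
Thus the above generators of $Z_b$ are cycles for $G$, and $H_b(G)_b=Z_b$.

It remains to show that $T_b:=\bigoplus_{k>b}H_b(G)_k$ is zero. This is a
finitely generated graded $A[\xi_0]$-module which vanishes over $U$. On
the open set $\xi_0\neq0$, the support of $G$ meets
$\{\xi_1=\ldots=\xi_n=0\}$ only over the origin, by (\ref{e}). This
intersection has dimension at most one. By (H2), the sequence
$\xi_1,\ldots,\xi_n$ is therefore regular on $G$ at its points. So $T_b$ is
killed by a power of $\xi_0$, and it has finite length.

Let $\fn$ be the graded maximal ideal of $A[\xi_0,\ldots,\xi_n]$, and let
$K$ be the Koszul complex of $G$, placed in degrees $-n,\ldots,0$. Since
$G$ has depth $n+1$, one has $H^i_\fn(K)=0$ for $i\leq0$. Consider the
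spectral sequence
\[
E_2^{r,-b}=H^r_\fn(H_b(G))\;\Longrightarrow\;H_\fn^{r-b}(K).
\]
For $b\geq1$ we have $H_b(G)/T_b=Z_b$, so $E_2^{0,-b}=T_b$. No differential
arrives at this term. For $r\geq2$ the differential $d_r$ sends it to a
subquotient of
\[
H^r_\fn(H_{b+r-1}(G))=H^r_\fn(Z_{b+r-1}),
\]
where $Z_m=0$ for $m>n$. This group is zero by (\ref{depth}). Hence $T_b$
is a subquotient of $H^{-b}_\fn(K)=0$.
\end{proof}

\begin{proposition}\label{lengths}
One has $\ell(A/I_0)=\nu_f(\beta)$ and, for $k\geq1$:
\[
\ell(\overline G_k)=e-\nu_f(\beta+k).
\]
\end{proposition}

\begin{proof}
The first equality is the constant term of Lemma \ref{hilbert}. By the
snake lemma, the length of the cokernel of $G_k\rightarrow G_k^{\rm pol}$
minus that of its kernel is $c_k-c_{k-1}$, where $c_k=0$ for $k<0$. So in
degree $k$, the cone of the map of Koszul complexes has Euler
characteristic
\[
\sum_{b=0}^n(-1)^b\binom nb(c_{k-b}-c_{k-b-1})=\nu_f(\beta+k),
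\]
again by Lemma \ref{hilbert}. For $k\geq1$, Lemma \ref{koszul} shows that
this number is $\ell(H_0(G^{\rm pol})_k)-\ell(H_0(G)_k)$. Finally
$H_0(G^{\rm pol})_k=R/JR$ and $H_0(G)_k=\overline G_k$.
\end{proof}

\section{Reduction to positive characteristic}

Fix an integer $a\geq0$. We spread out $f$, the resolution $\pi$ and the
components of $D$ over a finitely generated subring of $\C$. By generic
freeness and base change we may localize this ring so that the following
hold on every geometric closed fibre.

\medskip
\noindent{\bf i)} $X$ is smooth away from $0$, and $\pi$ is a log
resolution that is an isomorphism away from $0$, with the same
multiplicities as before.

\noindent{\bf ii)} For $k\leq a$ one has $R^i\pi_*\cH_k=0$ if $i\neq0$.
The modules $G_k=R^0\pi_*\cH_k$, with the action of the $\xi_i$, are the
reductions of those in characteristic zero.

\noindent{\bf iii)} The ideal $I_0=G_0$ contains $f$ and $J$. The lengths
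of $R/JR$, of $A/I_0$ and of $\overline G_k$, for $1\leq k\leq a$, are
given by (\ref{e}) and Proposition \ref{lengths}.

\medskip
There are such fibres in all large characteristics $p$. We take $p$
congruent to $1$ modulo the denominator of $\beta$, so that
\[
w:=\beta(p-1)
\]
is an integer with $0<w<p-1$ and $w\equiv-\beta$ modulo $p$. We work on
one such fibre and keep the same notation for the reduced objects.

Let $A'\subset A$ be the subring of $p$-th powers. The Frobenius pull-back
${\rm Fr}^*$ of $A$-modules is exact and multiplies lengths by $p^{n+1}$.
It takes an ideal $I$ to the ideal $I^{[p]}$ generated by the $p$-th powers
of its elements. Let $\cD=A\langle\partial_0,\ldots,\partial_n\rangle$ be
the ring of differential operators without divided powers. The
$\partial_i^p$ are central in $\cD$, and we denote by $\fz$ the ideal that
they generate.

\subsection{The module of poles}

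\begin{definition}
Let $P$ be the $A$-module with generators $u_0,u_1,\ldots$ and relations
\[
f\,u_{k+1}=-(\beta+k)\,u_k,\qquad k\geq0.
\]
We make it a left $\cD$-module by setting
$\partial_i(gu_k)=(\partial_ig)u_k+gf_iu_{k+1}$.
\end{definition}

One should think of $u_k$ as the $k$-th derivative of $t^{-\beta}$,
evaluated at $t=f$. Applying $\partial_i$ to the $k$-th relation gives
$f_i$ times the next one, so the action is well defined.

\begin{lemma}\label{blocks}
As an $A$-module, $P=P^{(0)}\oplus P^{(1)}\oplus\ldots$, where $P^{(l)}$ is
generated by $u_{w+lp}$ and
\[
P^{(0)}\cong A,\qquad P^{(l)}\cong A/(f^p)\quad\text{for }l\geq1.
\]
Moreover $\partial_i^pu_k=f_i^pu_{k+p}$ for all $k$, and
$P^{>a}:=\bigoplus_{l>a}P^{(l)}$ is a $\cD$-submodule which coincides with
$\fz^{a+1}P$ over $U$.
\end{lemma}

\begin{proof}
The coefficient $\beta+k$ vanishes exactly when $k\equiv w$ modulo $p$. So
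the presentation of $P$ splits into the block $u_0,\ldots,u_w$ and the
blocks $u_{w+(l-1)p+1},\ldots,u_{w+lp}$ for $l\geq1$. Within a block each
generator is a unit times $f$ times the next one, and for $l\geq1$ the
first generator is killed by $f$. This gives the decomposition.

Write $u_k$ as the class of $y^k\in A[y]$. Then $\partial_i$ acts as
$\partial_i+f_iy$. By Jacobson's formula, its $p$-th power acts as
$f_i^py^p+(\partial_i^{p-1}f_i)y=f_i^py^p$. The last assertion follows,
since $f,f_0,\ldots,f_n$ have no common zero on $U$.
\end{proof}

\subsection{The filtration by the $p$-curvature}

\begin{proposition}\label{conjugate}
There is a left $\cD$-module $L$, with a filtration by submodules
$L=L^0\supset\ldots\supset L^{a+1}=0$, and a $\cD$-linear map
$\lambda:L\rightarrow P/P^{>a}$ such that:

\smallskip
\noindent{\rm (1)} $L^k/L^{k+1}\cong{\rm Fr}^*G_k$ as $A$-modules, for
$0\leq k\leq a$. The operator $\partial_i^p$ maps $L^k$ into $L^{k+1}$, and
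for $k<a$ it induces ${\rm Fr}^*\xi_i$.

\noindent{\rm (2)} $\lambda$ is an isomorphism over $U$.

\noindent{\rm (3)} The image of $\lambda$ contains $I_0u_0$.
\end{proposition}

\begin{proof}
Equip $\Omega^\bullet$ with the differential $\nabla=d-\beta\,df/f$. Let
$\cC$ be the complex of right $\cD$-modules on $Y$ with terms
$\cC^q=\Omega^q\otimes_A\cD$, placed in degree $q-n-1$, and differential
\[
d_\cC(\omega\otimes T)=\nabla\omega\otimes T+
\sum_{i=0}^n dx_i\wedge\omega\otimes\partial_iT.
\]
We filter $\cC$ by the powers of $\fz$, with $\fz^l=\cD$ for $l\leq0$. We
first compute the cohomology sheaves of the graded pieces and the
connecting maps between them.

Set $\Delta:=\partial_0^{p-1}\cdots\partial_n^{p-1}$. One has
$\cD/\fz={\rm End}_{A'}(A)=A\otimes_{A'}\Delta A$. Here $\Delta A$ is a
free right $A$-module of rank one, and it is killed on the left by all the
$\partial_i$. Writing $\xi_i$ for the class of $\partial_i^p$, we get
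\[
\gr^l_\fz\cC=(\Omega^\bullet,\nabla)\otimes_{A'}\Delta A\otimes\Sym^l.
\]
Since $w\equiv-\beta$, multiplication by $f^w$ identifies
$(\Omega^\bullet,\nabla)$ with the complex
$(\Omega_Y^\bullet(\log D)(-C),d)$, where $C=B+w\,\pi^*X$. If a component
has multiplicity $m$ in $\pi^*X$, then its coefficient in $C$ is
$p\beta m+(\lceil\beta m\rceil-\beta m)$. Hence $\lceil C/p\rceil=B$, and
the inclusion
\[
\Omega_Y^\bullet(\log D)(-pB)\subset\Omega_Y^\bullet(\log D)(-C)
\]
is a quasi-isomorphism (see \cite[Section 3]{Ha} or \cite[Lemma 2.4]{LYZ}).
By the logarithmic Cartier isomorphism, the $q$-th cohomology sheaf of
$(\Omega^\bullet,\nabla)$ is therefore the Frobenius twist of $\Omega^q$.
Under this identification, the product with $x_i^{p-1}dx_i$ corresponds to
the product with $dx_i$.

Now let $\nabla\omega=0$, let $g\in A$, and let $\zeta$ be a monomial of
degree $l$ in the $\partial_i^p$. With
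$\Delta_i=\prod_{m\neq i}\partial_m^{p-1}$ we have
\[
d_\cC(\omega\otimes\Delta g\,\zeta)=
\sum_idx_i\wedge\omega\otimes\Delta_i\,g\,\partial_i^p\zeta.
\]
In $\cD/\fz$ one has
$1=-\sum_{s=0}^{p-1}x_i^s\,\partial_i^{p-1}x_i^{p-1-s}$, as one sees by
applying both sides to monomials. So in $\gr^{l+1}_\fz\cC$ the last
expression equals
\[
-\sum_i\sum_{s=0}^{p-1}x_i^s\,dx_i\wedge\omega\otimes
\Delta\,x_i^{p-1-s}g\,\partial_i^p\zeta.
\]
For $s<p-1$ the form $x_i^sdx_i\wedge\omega=\nabla(x_i^{s+1}\omega)/(s+1)$
is exact. Thus the connecting map is $-\sum_i(dx_i\wedge)\otimes\xi_i$,
which up to sign is the differential in (H3).

Consider the shifted filtration (Deligne's d\'ecalage)
\[
\cC_k^q:=\big\{z\in\fz^{\,k+q-n-1}\cC^q\;\big|\;
d_\cC z\in\fz^{\,k+q-n}\cC^{q+1}\big\},\qquad k\geq0.
\]
One has $\cC_0=\cC$. By \cite[1.3.3, 1.3.4]{De}, the quotient
$\cC_k/\cC_{k+1}$ maps by a quasi-isomorphism to the complex formed by the
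above cohomology sheaves, with $l=k+q-n-1$, and their connecting maps. We
have just identified this complex with the Frobenius twist of $\cH_k$,
tensored over $A'$ with $\Delta A$. So for $k\leq a$,
\[
R^i\pi_*(\cC_k/\cC_{k+1})=0\quad\text{for }i\neq0,\qquad
R^0\pi_*(\cC_k/\cC_{k+1})\cong{\rm Fr}^*G_k.
\]
Multiplication by $\partial_i^p$ sends $\cC_k$ into $\cC_{k+1}$ and induces
$\xi_i$. We set $L^k:=R^0\pi_*(\cC_k/\cC_{a+1})$ and pass from right to
left modules by means of $dx$. This proves (1).

Over $U$ the map $\pi$ is an isomorphism and $B=D=X$. Let $N$ be the top
cohomology sheaf of $\cC|_U$, regarded as a left module. Since
$\cC^{n+1}_{a+1}=\fz^{a+1}\cC^{n+1}$, we have $L|_U=N/\fz^{a+1}N$. The
module $N$ is generated by the class $u$ of $dx\otimes1$. Its relations are
\[
\theta u=-\beta\,(\theta f/f)\,u,
\]
for all vector fields $\theta$ tangent to $X$. The assignment
$u\mapsto u_0$ defines an isomorphism $N\cong P|_U$. Indeed, away from $X$
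both modules are free of rank one. Near a point of $X\cap U$ we may take
$f$ as a coordinate, and then the elements $\partial_f^ku$ give the
presentation of $P$. By Lemma \ref{blocks} we get
$L|_U\cong(P/P^{>a})|_U$.

The module $P/P^{>a}$ has depth at least $n\geq2$, so it equals its module
of sections over $U$. Hence restriction to $U$ defines the map $\lambda$,
and (2) holds. Finally, if $g\in I_0$ then $\pi^*(g\,dx)\otimes1$ is a
global section of $\cC^{n+1}$. Its class in $L$ is sent to $gu_0$, which
proves (3).
\end{proof}

\section{The main inequality}

We keep the setting of the previous section. Consider
\[
\overline P:=P\big/\big(P^{>a}+\partial_1^pP+\ldots+\partial_n^pP\big),
\]
and let $W\subset\overline P$ be the image of $L$. By Lemma \ref{blocks},
\begin{equation}\label{Pbar}
\overline P\cong A\oplus T,\qquad
T:=\Big(A\big/\big((f^p)+J^{[p]}\big)\Big)^{\oplus a},\qquad
\ell(T)=a\,e\,p^{n+1}.
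\end{equation}
We estimate the length of $\overline P/W$ from both sides.

\begin{lemma}\label{lower}
$\displaystyle\ell(\overline P/W)\geq p^{n+1}\sum_{k=0}^a\nu_f(\beta+k)$.
\end{lemma}

\begin{proof}
For $k\geq1$ the module $G_k$ is supported on $X$. So $L^1$ is a torsion
module, and its image $W^1$ lies in $T$. The induced map from
$L/L^1\cong I_0^{[p]}$ to $\overline P/T\cong A$ is surjective over $U$.
Since $A$ has depth at least $2$, this map is multiplication by a unit.
Hence $W\cap T=W^1$, and
\[
\ell(\overline P/W)=p^{n+1}\nu_f(\beta)+\ell(T)-\ell(W^1).
\]
The module $W^1$ is a quotient of
$L^1/(\partial_1^pL+\ldots+\partial_n^pL)$. By Proposition
\ref{conjugate}(1), the latter has a filtration whose graded pieces are
quotients of ${\rm Fr}^*\overline G_k$, for $1\leq k\leq a$. So by
Proposition \ref{lengths},
\[
\ell(W^1)\leq p^{n+1}\sum_{k=1}^a\big(e-\nu_f(\beta+k)\big).
\]
We conclude by (\ref{Pbar}).
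\end{proof}

\begin{lemma}\label{upper}
Let $m_p(k)$ be the number of $\gamma\in\{0,\ldots,p-1\}^n$ with
$|\gamma|\leq k$. Then
\[
\ell(\overline P/W)\leq e\sum_{k=0}^{w+ap}m_p(k).
\]
\end{lemma}

\begin{proof}
Let $Q_k\subset\overline P/W$ be the $A$-submodule generated by
$u_0,\ldots,u_k$. Then $Q_{w+ap}=\overline P/W$, and $Q_k/Q_{k-1}$ is
cyclic, generated by $u_k$. We exhibit three ideals that kill it.

It is killed by $f$. For $k\geq1$ this is a relation of $P$, and for $k=0$
it holds because $f\in I_0$.

It is killed by $J^{k+1}$. Indeed, $W$ is a $\cD$-submodule that contains
$f_iu_0$ for $1\leq i\leq n$, and for $|\gamma|=k$ one has
\[
\partial_1^{\gamma_1}\cdots\partial_n^{\gamma_n}(f_iu_0)\equiv
f_i\,f_1^{\gamma_1}\cdots f_n^{\gamma_n}\,u_k
\quad\text{modulo }Au_0+\ldots+Au_{k-1}.
\]

It is killed by $J^{[p]}$. For $k\geq p$ this follows from
$\partial_i^pu_{k-p}=f_i^pu_k$, and for $k<p$ from $J^{[p]}\subset J^{k+1}$.

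So $Q_k/Q_{k-1}$ is a quotient of $R/(J^{k+1}+J^{[p]})R$. The associated
graded module of this ring for the $J$-adic filtration is generated over
$R/JR$ by $m_p(k)$ monomials in $f_1,\ldots,f_n$. Hence
$\ell(Q_k/Q_{k-1})\leq e\,m_p(k)$.
\end{proof}

\begin{theorem}\label{main}
Let $f:(\C^{n+1},0)\rightarrow(\C,0)$ have an isolated critical point, with
$n\geq2$. Then for every real number $c$,
\[
\sum_{j\geq0}\nu_f(c-j)\;\leq\;(\mu+\mu')\int_{-\infty}^c\Phi_n(t)\,dt
\;=\;(\mu+\mu')\sum_{j\geq0}\Phi_{n+1}(c-j).
\]
\end{theorem}

\begin{proof}
The equality follows from $\Phi_{n+1}(c)=\int_{c-1}^c\Phi_n(t)\,dt$, and
the inequality is trivial for $c\leq0$. Suppose first that $c=a+\beta$,
with $a$ and $\beta$ as above. Lemmas \ref{lower} and \ref{upper} give
\[
\sum_{j\geq0}\nu_f(c-j)\leq
\frac{e}{p}\sum_{k=0}^{w+ap}\frac{m_p(k)}{p^n}
\]
for all large primes $p$ congruent to $1$ modulo the denominator of
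$\beta$. There are infinitely many such primes. As $p$ grows, $(w+ap)/p$
tends to $c$, and $m_p(k)/p^n-\Phi_n(k/p)$ tends to zero uniformly in $k$.
So the right-hand side tends to $e\int_0^c\Phi_n(t)\,dt$, and
$e=\mu+\mu'$.

The numbers $a+\beta$ are dense in $(0,\infty)$. The left-hand side of the
inequality is non-decreasing in $c$ and the right-hand side is continuous.
Thus the general case follows by approximating $c$ from above.
\end{proof}

\begin{remark}\label{sharp}
Take $f=x_0^d+\ldots+x_n^d$. Its spectrum consists of the numbers
$(i_0+\ldots+i_n)/d$ with $1\leq i_m\leq d-1$, and $\mu'/\mu=1/(d-1)$. So
for every $c>0$, the ratio of the two sides in Theorem \ref{main} tends to
$1$ as $d\rightarrow\infty$.

The term $\mu'$ cannot be dropped from a statement that covers all levels.
For $d=2$ one has $\mu=1$, with the single spectral number $(n+1)/2$. At
$c=(n+1)/2+k$, for an integer $k\geq n$, the left-hand side is $k+1$, while
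the integral is $k+1/2$.
\end{remark}

\section{Applications}

\subsection{Hodge numbers}

By a classical formula of Laplace one has
\[
\Phi_{n+1}(q+1)-\Phi_{n+1}(q)=\frac{E(n+1,q)}{(n+1)!}=:\varepsilon_q.
\]
These numbers add up to $1$, and $\varepsilon_q=\varepsilon_{n-q}$.

\begin{corollary}\label{convex}
For every convex function $\varphi:\{0,\ldots,n\}\rightarrow[0,\infty)$,
\[
\sum_{q=0}^n\varphi(q)\,h_q\leq(\mu+\mu')\sum_{q=0}^n\varphi(q)\,
\varepsilon_q,
\]
and the coefficient of $\mu+\mu'$ cannot be lowered.
\end{corollary}

\begin{proof}
Write $t_+=\max(t,0)$. Expanding $\varphi$ about a point where it is
minimal, we see that it is a non-negative combination of the constant
function $1$ and of the functions $(k-q)_+$ and $(q-k)_+$, with $k\in\Z$.
For the constant function the inequality says that $\mu\leq\mu+\mu'$. Next,
\[
\sum_q(k-q)_+\,h_q=\sum_{j\geq0}\nu_f(k-j),\qquad
\sum_q(k-q)_+\,\varepsilon_q=\sum_{j\geq0}\Phi_{n+1}(k-j).
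\]
So the case of $(k-q)_+$ is Theorem \ref{main} at $c=k$. Finally, by the
symmetry of the spectrum,
\[
\sum_q(q-k)_+\,h_q=\sum_{j\geq0}\#\{i\mid\alpha_i>k+1+j\}
\leq\sum_{j\geq0}\nu_f(n-k-j).
\]
So this case follows from Theorem \ref{main} at $c=n-k$ and the symmetry of
the $\varepsilon_q$. The last assertion follows from Remark \ref{sharp}.
\end{proof}

For example, when $n=4$ and $\varphi(q)=(2-q)_+$ we get:
\[
2p_g+h_1\leq\tfrac{7}{30}\,(\mu+\mu').
\]
The Eulerian distribution has variance $(n+2)/12$, so in every dimension
$n\geq2$:
\[
\sum_{q=0}^n\Big(q-\frac n2\Big)^2h_q\leq\frac{n+2}{12}\,(\mu+\mu').
\]

\subsection{A single level}

We finish by recording what Theorem \ref{main} gives towards Saito's
inequality (\ref{saito}) itself.

\begin{corollary}
Let $d$ be the multiplicity of $f$. For $0<c\leq n+1$ set
$\rho:=\Phi_{n+1}(c-1)/\Phi_{n+1}(c)$. Then:
\[
\nu_f(c)\leq\frac{d}{d-1}\cdot\frac{1}{1-\rho}\cdot\mu\,\Phi_{n+1}(c).
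\]
\end{corollary}

\begin{proof}
A sum of independent uniform variables has a log-concave density, so
$\Phi_{n+1}$ is log-concave. Hence
$\Phi_{n+1}(c-j)\leq\rho^j\,\Phi_{n+1}(c)$ for all $j\geq1$. Now use
Theorem \ref{main} and Teissier's inequality $\mu'\leq\mu/(d-1)$.
\end{proof}

For fixed $c$ one has $\Phi_{n+1}(c)\sim c^{n+1}/(n+1)!$ as
$n\rightarrow\infty$, so $\rho$ tends to zero exponentially fast. We do not
know how to remove the two extra factors for all $c\leq n/2$.

\end{document}
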